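\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\epsilon}
\newcommand{\eqD}{\overset{d}{=}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{The fractal dimension of Liouville quantum gravity:\\ sharp asymptotics and strict bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the fractal dimension of $\gamma$-Liouville quantum gravity (LQG) satisfies $d_\gamma=2+c_*\gamma^{4/3}+O(\gamma^{17/12})$ as $\gamma\to0$. The constant $c_*\in(0.13,1.55)$ is identified in terms of a variational problem for curves in a white noise potential. The best previous bounds placed $d_\gamma-2$ between constant multiples of $\gamma^{4/3}/\log\gamma^{-1}$ and $\gamma$. In particular, the formula $2+\gamma^2/2+\gamma/\sqrt6$ put forward by Ding and Gwynne fails for all small $\gamma$. We also show that $d_\gamma-2-\gamma^2/2$ is comparable to $\gamma^{4/3}$ on the whole interval $(0,2)$, and that the Ding--Gwynne bound coming from monotonicity is strict for every $\gamma\ne\sqrt{8/3}$.
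\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $h$ be a whole-plane Gaussian free field (GFF), let $h_\delta(z)$ be its average over $\partial B_\delta(z)$, and normalize so that $h_1(0)=0$. For $\gamma\in(0,2)$, $\gamma$-Liouville quantum gravity is the random geometry with formal metric tensor $e^{\gamma h}(dx^2+dy^2)$. Distances in this geometry are governed by one exponent $d_\gamma>2$. It describes the Liouville heat kernel \cite{DZZ} and the volume growth of balls in several random planar maps \cite{DG}, and it is the Hausdorff dimension \cite{GP2} of the LQG metric constructed in \cite{DDDF,GM2}. Its value is known only at $\gamma=\sqrt{8/3}$.

We study $d_\gamma$ through \emph{Liouville first passage percolation} (LFPP). Throughout the paper,
\begin{equation}\label{eqn-par}
\xi:=\frac{\gamma}{d_\gamma},\qquad Q:=\frac2\gamma+\frac\gamma2,\qquad \lambda:=1-\xi Q=1-\frac{2+\gamma^2/2}{d_\gamma}.
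\end{equation}
For a continuous function $\phi$, the \emph{$\phi$-length} of a piecewise $C^1$ path $P$ is $\int_Pe^{\xi\phi}\,|dz|$. The LFPP distance $D^\delta_h(z,w)$ is the infimum of the $h_\delta$-lengths of paths from $z$ to $w$. We rely on the following results of Ding and Gwynne \cite[Theorems 1.2 and 1.5, Proposition 1.7]{DG}.

\begin{thm}[\cite{DG}]\label{thm-dg}
For each $\gamma\in(0,2)$, we have $\log D_h^\delta(0,1)/\log\delta\to\lambda$ in probability as $\delta\to0$. The functions $\gamma\mapsto d_\gamma$ and $\gamma\mapsto\xi$ are continuous and strictly increasing, $d_\gamma$ is bounded, and $d_{\sqrt{8/3}}=4$. The function $\gamma\mapsto\lambda+\xi^2/2$ is non-decreasing.
\end{thm}

The known bounds for $d_\gamma$ are fairly close to each other near $\sqrt{8/3}$. For small $\gamma$ they do not determine even the order of $d_\gamma-2$. The best ones are
\begin{equation}\label{eqn-old}
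2+c\,\frac{\gamma^{4/3}}{\log\gamma^{-1}}\le d_\gamma\le2+\sqrt2\,\gamma+\frac{\gamma^2}{2},
\end{equation}
where the lower bound is due to Ding and Goswami \cite{DGo} and the upper bound is part of \cite[Theorem 1.2]{DG}. The main purpose of this paper is to close this gap, including the leading constant.

\subsection{Main results}

Let $W$ be a white noise on $\mathbb R^2$. For a continuous, piecewise affine $f:[0,1]\to\mathbb R$, set
\[
W(f):=\int_0^1\!\!\int_0^{f(x)}W(dx,dy),\qquad \En(f):=\frac12\int_0^1f'(x)^2\,dx .
\]
Thus $W(f)$ is a centered Gaussian process with $\E(W(f)-W(g))^2=\|f-g\|_1$. Let $\F_n$ be the space of continuous functions which are affine on each dyadic interval of length $2^{-n}$ and vanish at $0$ and $1$. Define
\begin{equation}\label{eqn-an}
A_n:=\sup_{f\in\F_n}\big[W(f)-\En(f)\big],\qquad a_n:=\E A_n,\qquad \alpha_n:=\frac{a_n}{n\log2},\qquad a_*:=\lim_{n\to\infty}\alpha_n .
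\end{equation}
This problem was studied by Otto, Palmieri and Wagner \cite{OPW,OP}, and $a_*$ is the constant $a^*$ of \cite[Theorem 1]{OP}.

\begin{thm}[Sharp asymptotics for $d_\gamma$]\label{thm-main}
As $\gamma\to0$,
\begin{equation}\label{eqn-main}
d_\gamma=2+c_*\gamma^{4/3}+O(\gamma^{17/12}),\qquad\text{where}\quad c_*:=(2\pi^2)^{1/3}a_*\in(0.13,1.55).
\end{equation}
Equivalently, $\lambda=(2\pi)^{2/3}a_*\,\xi^{4/3}+O(\xi^{17/12})$.
\end{thm}

By \cite[Theorem 1.6]{DG}, the same expansion holds for the ball volume exponent of the $\gamma$-mated-CRT map. Our second result applies to every $\gamma$.

\begin{thm}[Strict bounds for $d_\gamma$]\label{thm-strict}
For each $\gamma\in(0,2)$ we have $d_\gamma>2+\gamma^2/2$. Moreover, $\gamma\mapsto\lambda+\xi^2/2$ is strictly increasing. Consequently, with $\mathsf P(\gamma):=\frac13\big(4+\gamma^2+\sqrt{16+2\gamma^2+\gamma^4}\big)$,
\begin{equation}\label{eqn-P}
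d_\gamma<\mathsf P(\gamma)\quad\text{for }\gamma<\sqrt{8/3},\qquad d_\gamma>\mathsf P(\gamma)\quad\text{for }\gamma>\sqrt{8/3}.
\end{equation}
\end{thm}

\begin{cor}\label{cor-all}
There are universal constants $c,C>0$ such that
\[
c\,\gamma^{4/3}\le d_\gamma-2-\frac{\gamma^2}{2}\le C\gamma^{4/3},\qquad\forall\gamma\in(0,2).
\]
\end{cor}

\subsection{Discussion of the bounds}

Two closed formulas for $d_\gamma$ have received particular attention. Watabiki's prediction \cite{Wat} is equivalent to $\lambda=\xi^2$, and was disproved for small $\gamma$ in \cite{DGo}. The alternative $d_\gamma=2+\gamma^2/2+\gamma/\sqrt6$ of \cite[Equation (1.16)]{DG} is equivalent to $\lambda=\xi/\sqrt6$, and is consistent with \eqref{eqn-old}. Theorem~\ref{thm-main} shows that it too fails for all small $\gamma$. More generally, no formula for $d_\gamma$ which is valid near $0$ can be twice differentiable at $0$.

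We do not determine $d_\gamma$ for any new value of $\gamma$, and we have no closed form for $a_*$. We do not expect the error exponent $17/12$ to be optimal. The gains in Theorem~\ref{thm-strict} are not explicit, so they do not change the known numerical bounds at, say, $\gamma=\sqrt2$.

\subsection{Related works}

Gwynne and Pfeffer \cite{GP1} improved the lower bound of \cite{DG} on most of $(0,\sqrt{8/3})$ and the upper bound on $(\sqrt{8/3},2)$. Cardoso-Perell\'o and Contreras-Hip \cite{CC} recently improved both of these bounds by non-explicit amounts. Those works leave \eqref{eqn-old} unchanged. They also leave unchanged the non-strict form of \eqref{eqn-P}, which is from \cite{DG}. The non-strict inequality $d_\gamma\ge2+\gamma^2/2$ is due to Ang \cite{Ang}.

The exponent $4/3$, and the idea of building short LFPP paths by bending a segment slightly at each scale, are due to Ding and Goswami \cite{DGo}. The same exponent arises in minimax matching \cite{LS} and in the random field Ising model \cite{DW}. The existence of $a_*$ was proved in \cite{OP}, following \cite{OPW} for a closely related model, with the optimal error $a_n=a_*n\log2+O(1)$. Cheng, Otto and Palmieri \cite{COP} related $a_*$ to a white noise isoperimetric problem by replacing perimeter with Dirichlet energy and iterating over scales. We use this principle too. Our proofs do not depend on these papers, since the facts we need about \eqref{eqn-an} have short derivations from the Sudakov--Fernique inequality.

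The proof of Theorem~\ref{thm-strict} uses annuli which are cheaper to go around than to cross. Such annuli were used to constrain geodesics in \cite{FG,CC}; we apply them to the outer boundaries of metric balls. We combine them with a version of the classical length--width inequality, and with the coupling of \cite[Lemma 2.5]{DG}. Lipschitz functions are used in a related way in \cite{BGH}.

\subsection{Outline}

In \textbf{Section~\ref{sec-prelim}} we fix notation, give a heuristic for Theorem~\ref{thm-main}, and deduce that theorem from three propositions. In \textbf{Section~\ref{sec-var}} we study the problem \eqref{eqn-an}. In \textbf{Section~\ref{sec-lfpp}} we prove matching upper and lower bounds for LFPP distances. In \textbf{Section~\ref{sec-strict}}, the only one which uses the continuum LQG metric, we prove Theorem~\ref{thm-strict} and Corollary~\ref{cor-all}.

\section{Preliminaries}\label{sec-prelim}

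\subsection{Basic notation and Gaussian inequalities}

We identify $\mathbb C$ with $\mathbb R^2$, write $B_r:=B_r(0)$, and set $\kappa:=(2\pi)^{2/3}$. Before Section~\ref{sec-strict}, the letters $c,C$ denote positive universal constants which may change from line to line. Since $\xi\le\gamma/2$ is continuous and increasing in $\gamma$, it takes all small positive values.

We use Dudley's entropy bound and Gaussian concentration for suprema \cite[Chapters 1 and 2]{AT}. We also use the \emph{Sudakov--Fernique inequality} \cite[Theorem 2.2.3]{AT}: if $X,Y$ are centered Gaussian processes with $\E(X_s-X_t)^2\le\E(Y_s-Y_t)^2$ for all $s,t$, and $m$ is deterministic, then
\begin{equation}\label{eqn-sf}
\E\sup_t\,(X_t+m_t)\le\E\sup_t\,(Y_t+m_t).
\end{equation}
Expected suprema are understood as suprema over finite subsets of the index set.

Since $W(\theta\,\cdot)\eqD\theta^{1/2}W(\cdot)$, the substitution $f=(\sigma/\tau)^{2/3}g$ gives, for $\sigma,\tau>0$,
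\begin{equation}\label{eqn-scale}
\sup_{f\in\F_n}\big[\sigma W(f)-\tau\En(f)\big]\eqD\sigma^{4/3}\tau^{-1/3}A_n .
\end{equation}

\subsection{Heuristic derivation of the constant}

This subsection is not used in the proofs. For small $\xi$, a geodesic from $0$ to $1$ should look over many scales like the graph of a function $f$ with small slope. Its length is then about $1+\En(f)+\xi\int_0^1h(x,f(x))\,dx$. For nearly flat graphs, the last integral has almost the same increments as $\sqrt{2\pi}\,W(f)$. By \eqref{eqn-scale}, optimizing over $n$ dyadic scales shortens the path by about $\kappa\xi^{4/3}a_n$. This suggests $\lambda\approx\kappa a_*\xi^{4/3}$.

The approximation cannot hold over all scales at once, because the direction of the geodesic drifts. We therefore apply it to blocks of scales whose size is a negative power of $\xi$.

\subsection{Proof of Theorem~\ref{thm-main}, assuming the main estimates}

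\begin{prop}\label{prop-var}
We have $a_{n+m}\le a_n+a_m$, so $a_*=\inf_n\alpha_n$ exists. Moreover $a_n\le n$ and $0.05<a_*<0.573$.
\end{prop}

\begin{prop}\label{prop-short}
For small enough $\xi$ and $m=\lceil\xi^{-1/6}\rceil$, we have $\lambda\ge\kappa\xi^{4/3}(\alpha_m-C\xi^{1/12})$.
\end{prop}

\begin{prop}\label{prop-long}
For small enough $\xi$ and $n=\lceil\xi^{-5/6}\rceil$, we have $\lambda\le\kappa\xi^{4/3}(\alpha_n+C\xi^{1/12})$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Given a large integer $m$, choose $\gamma$ so that $\xi=m^{-6}$. Propositions~\ref{prop-short} and~\ref{prop-long} give $\alpha_m\le\alpha_{m^5}+Cm^{-1/2}$. Iterating, we get $a_*\le\alpha_m\le a_*+Cm^{-1/2}$. Inserting this into the same two propositions gives $\lambda=\kappa a_*\xi^{4/3}+O(\xi^{17/12})$.

By \eqref{eqn-par}, $d_\gamma=(2+\gamma^2/2)/(1-\lambda)=2+2\lambda+O(\gamma^2)$. Hence $\xi=\frac\gamma2(1+O(\gamma^{4/3}))$, and \eqref{eqn-main} holds with $c_*=2^{-1/3}\kappa a_*=(2\pi^2)^{1/3}a_*$. The numerical bounds follow from Proposition~\ref{prop-var}.
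\end{proof}

\section{The white noise variational problem}\label{sec-var}

Here we prove Proposition~\ref{prop-var} and two variants of it. The main observation is that splitting a function into two parts, and giving each part its own noise, can only increase the expected supremum. Indeed, let $W'$ be an independent copy of $W$, and suppose that each $f$ is assigned a decomposition $f=f_1+f_2$. Since $\|f-g\|_1\le\|f_1-g_1\|_1+\|f_2-g_2\|_1$, the inequality \eqref{eqn-sf} gives
\begin{equation}\label{eqn-split}
\E\sup_f\big[W(f)+m(f)\big]\le\E\sup_f\big[W(f_1)+W'(f_2)+m(f)\big]
\end{equation}
for any deterministic $m$. We also use the following consequence of scaling both coordinates. If $I$ is a dyadic interval of length $2^{-k}$, then the supremum of $W-\En$ over functions in $\F_n$ supported in $I$ has the law of $|I|A_{n-k}$.

\begin{proof}[Proof of Proposition~\ref{prop-var}]
For $f\in\F_{n+m}$, let $f_1\in\F_n$ be its interpolation on $2^{-n}\mathbb Z$ and let $f_2=f-f_1$. Then $\En(f)=\En(f_1)+\En(f_2)$. The supremum over $f_2$ splits into $2^n$ suprema, each with mean $2^{-n}a_m$. So \eqref{eqn-split} gives $a_{n+m}\le a_n+a_m$.

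Let $\mathsf b$ be a two-sided Brownian motion. It is known that $\E\max_t(\mathsf b_t-t^2/2)=0.996\ldots$ \cite{JLM}. The space $\F_1$ consists of the functions $t\min(x,1-x)$, so
\[
a_1=\E\max_t\big(\tfrac12\mathsf b_t-\tfrac12t^2\big)<2^{-4/3}.
\]
Hence $a_n\le n$ and $a_*<2^{-4/3}/\log2<0.573$.

For the lower bound, fix $t>0$ and let $\mathcal I$ be the set of intervals $[i4^{-j},(i+1)4^{-j}]\subset[0,1]$ with $0\le j<k$. For signs $e\in\{\pm1\}^{\mathcal I}$ let $f_e(x):=t\sum_Ie_I\operatorname{dist}(x,I^c)$. Then $f_e\in\F_{2k}$ and $\En(f_e)=kt^2/2$. Suppose $I$ is maximal among the intervals where $e$ and $e'$ differ. Since $\sum_{J\subsetneq I}|J|^2\le|I|^2/3$,
\[
\int_I|f_e-f_{e'}|\ge\frac t2\Big(|I|^2-\sum_{J\subsetneq I}|J|^2\Big)\ge\frac t3|I|^2\ge\frac t4\sum_{J\subseteq I}|J|^2 .
\]
So the increments of $W(f_e)$ dominate those of $\frac{\sqrt t}4\sum_Je_J|J|Z_J$, where the $Z_J$ are independent standard Gaussians. By \eqref{eqn-sf}, $a_{2k}\ge k\big(\sqrt{t/(8\pi)}-t^2/2\big)$. Taking $t=(32\pi)^{-1/3}$ gives $a_*\ge\frac{3}{4\log2}(32\pi)^{-2/3}>0.05$.
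\end{proof}

Let $\F_n'$ be defined like $\F_n$, but without the condition $f(1)=0$. The scaling \eqref{eqn-scale} has an obvious analogue for $\F_n'$.

\begin{lem}\label{lem-variants}
For all $n\ge1$,
\[
\E\sup_{f\in\F_n'}\big[W(f)-\En(f)\big]\le a_n+1\qquad\text{and}\qquad\E\sup_{f\in\F_n,\ \|f'\|_\infty\le n^2}\big[W(f)-\En(f)\big]\ge a_n-C .
\]
\end{lem}

\begin{proof}
For the first bound, apply \eqref{eqn-split} with $f_2(x)=f(1)x$. The extra term is $\E\max_t(\mathsf b_t/\sqrt2-t^2/2)\le1$. We turn to the second bound.

\step{Step 1: a second moment bound.} Let $f_*$ maximize $W-\En$ over a finite subset of $\F_n$ containing $0$. Then $\frac12\En(f_*)\le W(f_*)-\frac12\En(f_*)$, so $\E\,\En(f_*)\le2^{4/3}a_n$ by \eqref{eqn-scale}. By the Gaussian Poincar\'e inequality, the variance of the maximum is at most $\E\|f_*\|_1\le\E\sqrt{\En(f_*)}\le C\sqrt n$. Monotone convergence gives $\E A_n^2\le Cn^2$.

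\step{Step 2: truncating the slope.} Given $f\in\F_n$, call a dyadic interval of length at least $2^{1-n}$ \emph{steep} if the chord of $f$ over one of its halves has slope exceeding $n^2$ in absolute value. Let $f_1$ be obtained by replacing $f$ with its chord on each maximal steep interval $I$. By maximality, $\|f_1'\|_\infty\le n^2$. Write $f-f_1=\sum_Ir_I$ with $r_I$ supported in $I$. Then $\En(f)=\En(f_1)+\sum_I\En(r_I)$ and $\En(f)\ge\frac14n^4\sum_I|I|$. Hence
\[
(1+1/n)\En(f)\ge\En(f_1)+\sum_I\Big(\En(r_I)+\tfrac14n^3|I|\Big).
\]
Let $\widetilde a_n$ be the constrained expected supremum in the statement. Apply \eqref{eqn-split}, and bound the sum over maximal steep intervals by the sum of the positive parts over all dyadic intervals. Using \eqref{eqn-scale} and $(x-y)_+\le x^2/(4y)$, we get
\[
(1+1/n)^{-1/3}a_n\le\widetilde a_n+\sum_{k=0}^{n-1}\E\big(A_{n-k}-\tfrac14n^3\big)_+\le\widetilde a_n+n\,\frac{\E A_n^2}{n^3}\le\widetilde a_n+C .
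\]
Since $a_n\le n$, this concludes the proof.
\end{proof}

\section{Estimates for LFPP}\label{sec-lfpp}

We first replace the circle average process by a field with exact scale invariance and finite range of dependence. Next we compare the averages of this field along graphs with $W(f)$. We then prove Propositions~\ref{prop-short} and~\ref{prop-long}.

\subsection{White noise approximation}

Fix a smooth radial function $k$, supported in $B_{1/2}$, with $\int k^2=1$. Let $\mathcal N$ be a white noise on $\mathbb C\times(0,\infty)$. For $0<s\le t<\infty$ define the smooth field
\[
\phi_{s,t}(z):=\int_s^t\!\!\int_{\mathbb C}k\Big(\frac{z-w}{u}\Big)u^{-3/2}\,\mathcal N(dw,du).
\]
It has the following properties.
\begin{itemize}
\item Its law is invariant under isometries, $\phi_{rs,rt}(r\,\cdot)\eqD\phi_{s,t}$, and $\operatorname{Var}\phi_{s,t}(z)=\log(t/s)$.
\item Fields built from disjoint ranges of scales are independent.
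\item Its restrictions to two sets at distance at least $t$ are independent.
\end{itemize}
With $\widehat\nu(\omega)=\int e^{-i\omega\cdot z}\,d\nu(z)$, a finite signed measure $\nu$ satisfies
\begin{equation}\label{eqn-spec}
\operatorname{Var}\int\phi_{s,t}\,d\nu=\frac1{(2\pi)^2}\int|\widehat\nu|^2\,\mathsf S_{s,t}\,d\omega,\qquad\mathsf S_{s,t}(\omega):=\int_s^tu\,|\widehat k(u\omega)|^2\,du .
\end{equation}
Plancherel's theorem gives $\mathsf S_{0,\infty}(\omega)=2\pi|\omega|^{-2}$. So $\phi_{0,\infty}$, viewed modulo additive constant, is a whole-plane GFF.

For $b\le1/2$ and $T=\log b^{-1}$, the fields $\phi_{b,1}$, $b\nabla\phi_{b,1}$ and $b^2\nabla^2\phi_{b,1}$ have pointwise variances $T$, $O(1)$ and $O(1)$. Dudley's bound and Gaussian concentration give, for $u>0$,
\begin{equation}\label{eqn-sup}
\P\Big[\sup_{B_{10}}|\phi_{b,1}|>CT+u\sqrt T\Big]+\P\Big[b\sup_{B_{10}}|\nabla\phi_{b,1}|>C\sqrt T+u\Big]\le Ce^{-cu^2}.
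\end{equation}

\begin{lem}\label{lem-couple}
The fields can be coupled so that $\E\sup_{B_3}|h_\delta-\phi_{\delta,1}|\le C\sqrt{\log\delta^{-1}}$ for $\delta\le1/2$.
\end{lem}

\begin{proof}
Let $\sigma_{z,r}$ be the uniform probability measure on $\partial B_r(z)$, and take $h_\delta(z)=\int\phi_{0,\infty}\,d(\sigma_{z,\delta}-\sigma_{0,1})$. Then $h_\delta(z)-\phi_{\delta,1}(z)$ equals
\[
\int\phi_{0,\delta}\,d\sigma_{z,\delta}-\int\phi_{0,1}\,d\sigma_{0,1}+\int\big(\phi_{\delta,1}-\phi_{\delta,1}(z)\big)\,d\sigma_{z,\delta}+\int\phi_{1,\infty}\,d(\sigma_{z,\delta}-\sigma_{0,1}).
\]
The first two terms have the same finite variance, by scaling. The last two have bounded variance for $z\in B_3$, since $\E|\nabla\phi_{s,t}|^2\le Cs^{-2}$. For $|z-w|\le\delta$, the increments of $h_\delta$ and of $\phi_{\delta,1}$ have variance at most $C|z-w|/\delta$; for $h_\delta$ this is the usual circle average estimate (see \cite[Proposition 2.1]{HMP}). Now apply Dudley's bound.
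\end{proof}

Consequently, with probability tending to $1$, the $h_\delta$-length and the $\phi_{\delta,1}$-length of every path in $B_3$ agree up to a factor $\delta^{o(1)}$.

\subsection{Averages along graphs}

For a continuous $f:[0,1]\to\mathbb R$, let
\[
X_{s,t}(f):=\int_0^1\phi_{s,t}(x,f(x))\,dx .
\]
For $s=0$ this is defined as a limit in $L^2$, which exists by part (a) below.

\begin{lem}\label{lem-graph}
Let $0\le s<t\le1$ and let $f,g$ be continuous.
\begin{enumerate}
\item[(a)] $\operatorname{Var}X_{s,t}(f)\le2t$.
\item[(b)] $\E(X_{s,t}(f)-X_{s,t}(g))^2\le2\pi\|f-g\|_1$.
\item[(c)] If $f,g$ vanish at $0$ and $1$ and are $\beta$-Lipschitz with $\beta\in(0,1]$, then
\[
\E(X_{0,1}(f)-X_{0,1}(g))^2\ge2\pi(1-C\beta)\|f-g\|_1 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The covariance of $\phi_{s,t}$ is $\int_s^t(k*k)((z-w)/u)\,du/u$. The function $k*k$ is bounded by $1$ and vanishes outside $B_1$, which gives (a).

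Let $\nu$ be the difference of the images of Lebesgue measure under $x\mapsto(x,f(x))$ and $x\mapsto(x,g(x))$. Then $\nu=-\partial_y\chi$, where $\chi$ is the signed indicator of the region between the graphs. So $|\widehat\nu(\omega)|\le|\omega||\widehat\chi(\omega)|$. Part (b) follows from \eqref{eqn-spec}, the bound $\mathsf S_{s,t}\le2\pi|\omega|^{-2}$, and $\|\chi\|_2^2=\|f-g\|_1$.

For (c), put $u=f-g$, $w=|u(x)|/2$ and $v=y-(f(x)+g(x))/2$. Define
\[
\psi(x,y):=\operatorname{sgn}(u(x))\operatorname{sgn}(v)\min\big\{|v|,\ (w-\beta(|v|-w))_+\big\}
\]
for $x\in[0,1]$, and $\psi:=0$ otherwise. This function is Lipschitz and compactly supported. It equals $w$ on the graph of $f$ and $-w$ on the graph of $g$, so $\int\psi\,d\nu=\|u\|_1$. Between the graphs, $|\nabla\psi|^2\le1+\beta^2$. On the rest of its support, which has area $\|u\|_1/\beta$, we have $|\nabla\psi|^2\le10\beta^2$. Hence $\|\nabla\psi\|_2^2\le(1+11\beta)\|u\|_1$. By the Cauchy--Schwarz inequality,
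\[
\frac1{(2\pi)^2}\int|\widehat\nu|^2\,\mathsf S_{0,\infty}\,d\omega\ge2\pi\frac{(\int\psi\,d\nu)^2}{\|\nabla\psi\|_2^2}\ge\frac{2\pi\|u\|_1}{1+11\beta}.
\]
It remains to subtract the scales above $1$. Since $|\widehat\chi|\le\|u\|_1\le\beta$ and $\int|\omega|^2\mathsf S_{1,\infty}\,d\omega<\infty$, they contribute at most $C\beta\|u\|_1$.
\end{proof}

\subsection{Upper bound for LFPP distances}

To prove Proposition~\ref{prop-short}, we use the coarse field to choose a nearly flat graph, cut it into short edges, and repeat the construction along each edge. The edges are much shorter than the finest scale of the coarse field, so this field is almost constant near each edge. The scales in between are averaged out.

\begin{proof}[Proof of Proposition~\ref{prop-short}]
Set
\[
j:=\lceil2\log_2\xi^{-1}\rceil,\qquad b:=2^{-m-j},\qquad r:=2^{-m-2j},\qquad\beta:=\xi^{1/4},\qquad T:=\log b^{-1}\le Cm .
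\]

\step{Step 1: choice of the graph.} Let $\mathcal G$ be the set of $\beta$-Lipschitz functions in $\F_m$. Let $\sigma^2:=2\pi(1-C\beta)\xi^2$, with $C$ as in Lemma~\ref{lem-graph}(c). For small $\xi$ we have $\beta\sigma^{-2/3}\ge m^2$ and $\beta a_m\le1$. Apply \eqref{eqn-sf}, then the substitution $f=\sigma^{2/3}g$, then Lemma~\ref{lem-variants}. This gives a finite set $\mathcal G_0\subset\mathcal G$ with
\[
\E\max_{f\in\mathcal G_0}\big[-\xi X_{0,1}(f)-\En(f)\big]\ge\sigma^{4/3}(a_m-C)\ge\kappa\xi^{4/3}(a_m-C).
\]
By Lemma~\ref{lem-graph}(a) and (b), the set $\mathcal G$ has diameter at most $C\sqrt b$ in the canonical metric of $X_{0,b}$. It is covered by $(C/u^2)^{2^m}$ balls of radius $u$ in that metric. By Dudley's bound, $\E\max_{\mathcal G_0}|X_{0,b}|\le C\sqrt{2^mbT}\le C\xi\sqrt T$.

From now on let $f$ minimize $\xi X_{b,1}+\En$ over $\mathcal G_0$. It is determined by $\phi_{b,1}$. Since $\xi^2\sqrt T\le\xi^{4/3}$,
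\begin{equation}\label{eqn-gain}
\E\big[\xi X_{b,1}(f)+\En(f)\big]\le-\kappa\xi^{4/3}(a_m-C).
\end{equation}

\step{Step 2: length of the graph.} The points $z_i=(ir,f(ir))$ cut the graph into straight edges $[z_i,z_{i+1}]$ of lengths $\ell_i\in[r,2r]$. Define
\[
\phi_i^*:=\sup_{B_{4r}(z_i)}\phi_{b,1},\qquad Z:=\E\sum_i\ell_ie^{\xi\phi_i^*},\qquad V:=6r\sup_{B_3}|\nabla\phi_{b,1}|,\qquad Y:=V+\sup_{B_3}|\phi_{b,1}|.
\]
On the $i$th edge, $\phi_i^*\le\phi_{b,1}+V$. For $v\ge0$ we have $e^t(1+v)\le1+t+v+(t^2+v|t|)e^{|t|}$. Therefore
\begin{align*}
\sum_i\ell_ie^{\xi\phi_i^*}&\le\int_0^1e^{\xi(\phi_{b,1}(x,f(x))+V)}\big(1+\tfrac12f'(x)^2\big)\,dx\\
&\le1+\xi X_{b,1}(f)+\En(f)+\xi V+(\xi^2Y^2+\beta^2\xi Y)e^{\xi Y}.
\end{align*}
By \eqref{eqn-sup}, the last two terms have mean at most $C(\xi^3\sqrt T+\xi^2T^2+\beta^2\xi T)\le C\xi^{4/3}$. Also $(b/r)^{\xi^2/2}\le1+\xi^{4/3}$. Together with \eqref{eqn-gain}, this gives
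\begin{equation}\label{eqn-q}
(b/r)^{\xi^2/2}Z\le q:=1-\kappa\xi^{4/3}(a_m-C).
\end{equation}
By Proposition~\ref{prop-var}, $q\in(0,1)$ for small $\xi$.

\step{Step 3: iteration.} For $\delta\le1$, let $L(\delta)$ be the expected infimum of the $\phi_{\delta,1}$-lengths of paths from $0$ to $1$ in $B_2$. Let $\delta<r$ and condition on $\phi_{b,1}$. Consider paths from $z_i$ to $z_{i+1}$ in $B_{2\ell_i}(z_i)\subset B_2$, and write
\[
\phi_{\delta,1}=\phi_{b,1}+\phi_{\ell_i,b}+\phi_{\delta,\ell_i}.
\]
We bound the first field by $\phi_i^*$, choose the path using only the third, and average over the second. By independence and scaling, the conditional expected infimum is at most $e^{\xi\phi_i^*}(b/\ell_i)^{\xi^2/2}\ell_iL(\delta/\ell_i)$. Concatenating these paths and using \eqref{eqn-q},
\[
L(\delta)\le q\sup\big\{L(\delta'):\delta/(2r)\le\delta'\le\delta/r\big\}.
\]
Let $\lambda_0:=\log q/\log r>0$. The straight segment shows that $L\le r^{-\xi^2/2}$ on $[r,1]$. By induction, $L(\delta)\le K\delta^{\lambda_0}$ for all $\delta\le1$, with $K=K(\xi)$. Markov's inequality, Lemma~\ref{lem-couple} and Theorem~\ref{thm-dg} now give
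\[
\lambda\ge\lambda_0\ge\frac{\kappa\xi^{4/3}(a_m-C)}{(m+2j)\log2}\ge\kappa\xi^{4/3}\Big(\alpha_m-\frac{Cj}m\Big).
\]
Since $j/m\le C\xi^{1/12}$, the proposition follows.
\end{proof}

\subsection{Lower bound for LFPP distances}

We now have to control all paths, including those which backtrack or have steep portions. We first show that, within one block of scales, a path of nearly minimal length mostly coincides with a graph whose Dirichlet energy is essentially bounded by the excess length of the path. The resulting estimate fails with such small probability that, when we iterate it, all failures at the next scale fit into one small disk.

In this subsection $\xi$ is small and
\[
n=\lceil\xi^{-5/6}\rceil,\qquad M:=2^n,\qquad\rho:=1/M,\qquad\eta:=\xi^{1/12},\qquad\phi:=\phi_{\rho,1}.
\]
These parameters satisfy
\begin{equation}\label{eqn-choice}
\xi n\le2\eta^2,\qquad\rho\le\xi\sqrt n\le\xi^{4/3}\eta n .
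\end{equation}
A \emph{chain} is a sequence $z_0,\dots,z_N\in B_3$ with $|z_{i+1}-z_i|\le\rho$ and $|z_N-z_0|=1$. Its \emph{weight} is $\mathsf w:=\rho\sum_{i<N}e^{\xi\phi(z_i)}$.

\begin{lem}\label{lem-block}
There is a universal constant $C_0$ such that with probability at least $1-M^{-6}$,
\begin{equation}\label{eqn-reg}
\sup_{B_{10}}|\phi|\le C_0n,\qquad\sup_{B_{10}}|\nabla\phi|\le C_0M\sqrt n,
\end{equation}
and every chain has weight at least $1-\kappa\xi^{4/3}(a_n+C\eta n)$.
\end{lem}

\begin{proof}
By \eqref{eqn-sup}, we can choose $C_0$ so that \eqref{eqn-reg} fails with probability at most $M^{-7}$. Assume that it holds. By \eqref{eqn-choice}, $\frac12\le e^{\xi\phi}\le2$ on $B_{10}$.

\step{Step 1: choice of coordinates.} Fix a deterministic family $\mathcal R$ of at most $CM^3$ isometries with the following property: for any $p,p'\in B_3$ with $|p-p'|=1$, some $R\in\mathcal R$ has $|R(0)-p|\le\rho$ and $|R(1)-p'|\le\rho$. Given a chain, choose $R$ for its endpoints, and add $R(0)$ and $R(1)$ as new first and last points. This increases the weight by at most $4\rho$, which is negligible by \eqref{eqn-choice}.

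We now work in the coordinates given by $R$, and keep the notation $\phi$, $N$ and $\mathsf w$. So $z_i=(x_i,y_i)$ with $z_0=0$ and $z_N=1$. Let
\[
w_i:=\rho-(x_{i+1}-x_i)\ge0,\qquad\mathsf e:=\sum_{i<N}w_i=N\rho-1 .
\]
Note that $(y_{i+1}-y_i)^2\le2\rho w_i$. If $\mathsf e>1$ then $\mathsf w\ge1$, so we may assume that $\mathsf e\le1$.

\step{Step 2: from the chain to a graph.} Set $i_0=0$. Given $i_k$, let $i_{k+1}$ be the least $i\in(i_k,N]$ such that
\[
w_{i_k}+\dots+w_{i-1}\le\eta\rho\,(i-i_k).
\]
Stop at the first index $i_K$ for which there is no such $i$. Consider a block $[i_k,i_{k+1})$ with $l$ steps, and let $\mathsf e_k\le\eta\rho l$ be the sum of its $w_i$. Its displacement satisfies
\[
\Delta x=\rho l-\mathsf e_k\ge(1-\eta)\rho l,\qquad(\Delta y)^2\le2\rho l\,\mathsf e_k,
\]
the second bound by the Cauchy--Schwarz inequality. Let $g:[0,\infty)\to\mathbb R$ interpolate linearly between the points $z_{i_k}$ and be constant after $x_{i_K}$. Then $g(0)=0$, $g$ is $1$-Lipschitz, and
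\begin{equation}\label{eqn-energy}
\frac12\int_0^\infty g'(x)^2\,dx=\sum_k\frac{(\Delta y)^2}{2\Delta x}\le\frac{\mathsf e}{1-\eta}.
\end{equation}

Call $i$ \emph{regular} if $\{i\}$ is one of the blocks $[i_k,i_{k+1})$. For a block with $l\ge2$, minimality gives $\mathsf e_k>\eta\rho(l-1)\ge\eta\rho l/2$. The leftover range $[i_K,N)$, if non-empty, satisfies the same bound. Hence at most $2\mathsf e/(\eta\rho)$ indices are not regular.

For regular $i$, the graph of $g$ over $J_i:=[x_i,x_{i+1}]$ is the segment $[z_i,z_{i+1}]$, and $|J_i|=\rho-w_i$. These intervals have disjoint interiors. Their union $U$ lies in $[0,1+\mathsf e]$ and has measure at least $1-2\mathsf e/\eta$. So $|U\triangle[0,1]|\le4\mathsf e/\eta$. By \eqref{eqn-reg}, each regular $i$ satisfies
\[
\Big|\rho\,\phi(z_i)-\int_{J_i}\phi(x,g(x))\,dx\Big|\le C_0nw_i+C_0\rho\sqrt n .
\]
Let $f\in\F_n'$ be the interpolation of $g$ on $\rho\mathbb Z\cap[0,1]$. Then $|f-g|\le\rho$ on $[0,1]$, and $\En(f)\le\mathsf e/(1-\eta)$ by \eqref{eqn-energy}. Sum the last display over regular $i$, and use \eqref{eqn-reg} for the other indices, for $U\triangle[0,1]$, and to replace $g$ by $f$. We obtain
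\begin{equation}\label{eqn-sumint}
\Big|\rho\sum_{i<N}\phi(z_i)-X^R(f)\Big|\le\frac{Cn\,\mathsf e}{\eta}+C\sqrt n,
\end{equation}
where $X^R$ is $X_{\rho,1}$ computed in the coordinates given by $R$.

\step{Step 3: comparison with white noise.} By $e^t\ge1+t$, \eqref{eqn-sumint} and \eqref{eqn-choice},
\[
\mathsf w\ge1+\mathsf e+\xi\rho\sum_{i<N}\phi(z_i)\ge1+(1-C\eta)\mathsf e+\xi X^R(f)-C\xi\sqrt n .
\]
So there is a universal $C_1$ such that $\mathsf w\ge1-Y_R-C\xi\sqrt n$, where
\[
Y_R:=\sup_{f\in\F_n'}\big[-\xi X^R(f)-(1-C_1\eta)\En(f)\big].
\]
For fixed $R$, the process $X^R$ has the law of $X_{\rho,1}$. By Lemma~\ref{lem-graph}(b), \eqref{eqn-sf}, scaling, and Lemma~\ref{lem-variants},
\[
\E Y_R\le\kappa\xi^{4/3}(1-C_1\eta)^{-1/3}(a_n+1)\le\kappa\xi^{4/3}(a_n+C\eta n).
\]
By Lemma~\ref{lem-graph}(a) and Gaussian concentration, $\P[Y_R>\E Y_R+6\xi\sqrt n]\le e^{-9n}\le M^{-12}$. A union bound over $\mathcal R$ and \eqref{eqn-choice} conclude the proof.
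\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-long}]
By Lemma~\ref{lem-block} and \eqref{eqn-choice}, there is a number
\[
q=1-\kappa\xi^{4/3}(a_n+C\eta n)\in(0,1)
\]
such that, on the event of that lemma, every chain satisfies
\begin{equation}\label{eqn-qq}
e^{-C_0\xi\sqrt n}(\mathsf w-44\rho)\ge q .
\end{equation}
Call a path a \emph{crossing} if it ends when it first reaches distance $1$ from its starting point. For $j\ge0$ and $z\in\mathbb Z^2$, let $G_j(z)$ be the event that every crossing started in $z+[0,1]^2$ has $\phi_{\rho^j,1}$-length at least $q^j$. We show by induction that
\begin{equation}\label{eqn-ind}
\P[G_j(z)]\ge1-M^{-5}.
\end{equation}
This is trivial for $j=0$. Assume it for $j$. By stationarity, it suffices to treat $G_{j+1}(0)$.

\step{Step 1: bad squares.} Call the square $\rho(z+[0,1]^2)$ \emph{bad} if $G_j(z)$ fails for the field $\phi_{\rho^{j+1},\rho}(\rho\,\cdot)$, which has the law of $\phi_{\rho^j,1}$. The event $G_j(z)$ depends only on the field in $z+[-1,2]^2$. So the events for $z$ and $z'$ are independent when $|z-z'|_\infty\ge5$. At most $CM^2$ of the squares meet $[-1,2]^2$. Hence, except with probability $CM^4M^{-10}$, all of the bad ones among them lie in a single closed disk $\mathcal D$ of radius $10\rho$.

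Assume that this holds and that the event of Lemma~\ref{lem-block} occurs. The total probability of failure is at most $CM^{-6}\le M^{-5}$.

\step{Step 2: from a crossing to a chain.} Let $P$ be a crossing started in $[0,1]^2$, and let $z_0$ be its starting point. Given $z_i$, follow $P$ until it first reaches distance $\rho$ from $z_i$, or until it ends, and call the resulting point $z_{i+1}$. We make one exception. The first time that some $z_i$ lies in $\mathcal D$, we join it by $20$ equal straight steps to the point where $P$ last visits $\mathcal D$, and resume the procedure from there.

The result is a chain. We discard the $20$ inserted steps, the step after them, and the final step. These contribute at most $44\rho$ to the weight. Each remaining step corresponds to a piece of $P$ which starts at a point $z_i\notin\mathcal D$ and runs until it first reaches distance $\rho$ from $z_i$. These pieces occupy disjoint time intervals.

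The point $z_i$ lies in a square which is not bad, so the piece has $\phi_{\rho^{j+1},\rho}$-length at least $\rho q^j$. By \eqref{eqn-reg}, $\phi\ge\phi(z_i)-C_0\sqrt n$ along the piece. So the $\phi_{\rho^{j+1},1}$-length of $P$ is at least
\[
q^je^{-C_0\xi\sqrt n}(\mathsf w-44\rho)\ge q^{j+1},
\]
by \eqref{eqn-qq}. This proves \eqref{eqn-ind}.

\step{Step 3: conclusion.} Every path from $0$ to $1$ begins with a crossing contained in $\overline{B_1}$. By \eqref{eqn-ind}, Lemma~\ref{lem-couple} and Theorem~\ref{thm-dg}, applied with $\delta=\rho^j$ and $j\to\infty$,
\[
\lambda\le\frac{\log q^{-1}}{n\log2}\le\kappa\xi^{4/3}(\alpha_n+C\eta).
\]
In the last step we used $1-q\le C\xi^{1/2}$ to expand the logarithm.
\end{proof}

\section{Strict bounds for all $\gamma$}\label{sec-strict}

We show that the outer boundaries of LQG metric balls avoid all but a polynomially small fraction of the boxes of a fine grid. This gives a polynomial gain in two first moment estimates, one for each assertion of Theorem~\ref{thm-strict}. Constants in this section may depend on the fixed parameters, but not on $\delta$ or $z$.

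\subsection{Background on the LQG metric}

Write $\mathbb A_{r,s}(z):=B_s(z)\setminus\overline{B_r(z)}$. We use the following facts about the $\gamma$-LQG metric $D_h$.

\step{Axioms} \cite[Theorem 1.2]{GM2}. The metric $D_h$ is a length metric inducing the Euclidean topology. The lengths of paths in an open set are determined by the field in that set. Adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$. The affine coordinate change formula gives
\begin{equation}\label{eqn-cov}
r^{-\xi Q}e^{-\xi h_r(z)}D_h(z+r\,\cdot,z+r\,\cdot)\eqD D_h .
\end{equation}

\step{Moments} \cite[Theorems 1.8 and 1.9]{DFGPS}. The $D_h$-diameter of $B_1$ has finite moments of all positive orders below $4d_\gamma/\gamma^2$, and in particular of order $2$. Let $U$ be a connected open set and let $K_1,K_2\subset U$ be disjoint, compact, connected sets which are not singletons. Then the distance from $K_1$ to $K_2$ along paths in $U$ has finite moments of all real orders.

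\step{Iteration over annuli} \cite[Lemma 3.1]{GM1}. Fix $z$ and distinct powers $r_1,\dots,r_K$ of $1/100$. Let $E_k$ be an event of probability at least $p$, determined by the restriction of the GFF to $\mathbb A_{r_k/2,5r_k}(z)$ modulo additive constant.
\begin{enumerate}
\item[(i)] For each $a>0$ there are $p<1$ and $C$ such that at least $K/2$ of the $E_k$ occur, except with probability $Ce^{-aK}$.
\item[(ii)] For each $p>0$ there are $a,C>0$ such that some $E_k$ occurs, except with probability $Ce^{-aK}$.
\end{enumerate}

Let $\mathsf I_r(z):=D_h(\partial B_r(z),\partial B_{2r}(z))$. Let $\mathsf O_r(z)$ be the infimum of the $D_h$-lengths of loops in $\mathbb A_{3r,4r}(z)$ which separate its two boundary circles. Such a loop can be assembled from crossings of finitely many rectangles. So $\mathsf O_1(0)$ and $1/\mathsf I_1(0)$ have finite moments of all positive orders.

\subsection{Outer boundaries of metric balls}

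Let $\tau:=D_h(0,\partial B_{1/2})$. For $0<t<\tau$, let $\mathcal B_t\subset B_{1/2}$ be the closed $D_h$-ball of radius $t$ about $0$. Let $\Gamma_t$ be the boundary of the unbounded component of $\mathbb C\setminus\mathcal B_t$. Since $\mathcal B_t$ is compact and connected, $\Gamma_t$ is connected. Also $D_h(0,\cdot)=t$ on $\Gamma_t$.

\begin{lem}\label{lem-hole}
Suppose $|z|>4r$. The set of $t$ for which $\Gamma_t$ meets $B_r(z)$ has diameter at most $\mathsf O_r(z)$. It is empty on the event $H_r(z):=\{\mathsf O_r(z)<\mathsf I_r(z)\}$.
\end{lem}

\begin{proof}
Let $\pi$ be a separating loop in $\mathbb A_{3r,4r}(z)$ of length $\ell$, and let $t_0:=D_h(0,\pi)$. Suppose $\Gamma_t$ meets $B_r(z)$. A path from $0$ to $B_r(z)$ must hit $\pi$ and then cross $\mathbb A_{r,2r}(z)$, so $t\ge t_0+\mathsf I_r(z)$. Also $t<t_0+\ell$. Otherwise $\pi\subset\mathcal B_t$, and the open set $B_r(z)$ would be disjoint from the unbounded component of $\mathbb C\setminus\mathcal B_t$. Letting $\ell$ decrease to $\mathsf O_r(z)$ gives both claims.
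\end{proof}

Fix $\ep\in(0,1/4)$ so that the event $F:=\{B_{2\ep}\subset\mathcal B_{\tau/2}\}$ has probability at least $1/2$. For small $\delta$, let
\[
\mathcal Z_\delta:=\{z\in\delta\mathbb Z^2:\ep\le|z|\le2/3\}.
\]
On $F$, the balls $B_\delta(z)$ with $z\in\mathcal Z_\delta$ cover $\Gamma_t$ for every $t\in[\tau/2,\tau)$. Let $N_\delta(z)$ be the event that $H_r(z)$ fails for every power $r$ of $1/100$ in $[\delta,\ep/10]$. By Lemma~\ref{lem-hole}, for $z\in\mathcal Z_\delta$,
\begin{equation}\label{eqn-times}
\operatorname{Leb}\{t:\Gamma_t\cap B_\delta(z)\ne\emptyset\}\le\mathsf O_\delta(z)\mathbf 1_{N_\delta(z)} .
\end{equation}

\begin{lem}\label{lem-nohole}
Write $h=\cos\theta\,g+\sin\theta\,g'$, where $\theta\in(0,\pi/2]$ and $g,g'$ are independent normalized whole-plane GFFs. There is $a>0$ such that for small $\delta$ and each $z\in\mathcal Z_\delta$,
\[
\P\big[\,\P[N_\delta(z)\mid g]>\delta^a\,\big]\le C\delta^3 .
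\]
In particular, $\P[N_\delta(z)]\le C\delta^{a\wedge3}$.
\end{lem}

\begin{proof}
The event $H_r(z)$ is determined by the restrictions of $g$ and $g'$ to $\mathbb A_{r/2,5r}(z)$, modulo additive constants. So $p_r(z):=\P[H_r(z)\mid g]$ is determined by the restriction of $g$ in the same sense. By \eqref{eqn-cov} and its derivation from the coordinate change formula, the law of $p_r(z)$ does not depend on $r$ or $z$.

We claim that $p_r(z)>0$ a.s. Let $f$ be smooth, compactly supported in $\mathbb A_{2r,5r}(z)$, and equal to $1$ on $\mathbb A_{3r,4r}(z)$. Replacing $g'$ by $g'-Lf$ multiplies $\mathsf O_r(z)$ by $e^{-\xi L\sin\theta}$ and does not change $\mathsf I_r(z)$. So the conditional probability of $H_r(z)$ for the modified field tends to $1$ as $L\to\infty$. The laws of $g'$ and $g'-Lf$ modulo constants are equivalent by the Cameron--Martin theorem, which proves the claim.

The definition of $N_\delta(z)$ involves $K=\log_{100}\delta^{-1}+O(1)$ radii. By the claim, $\P[p_r(z)\ge p]\to1$ as $p\to0$. By (i) applied to $g$, there is therefore $p>0$ such that, except with probability $C\delta^3$, at least $K/2$ of these radii have $p_r(z)\ge p$. Now condition on $g$ and apply (ii) to $g'$ along those radii.
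\end{proof}

\subsection{Proof of Theorem~\ref{thm-strict} and Corollary~\ref{cor-all}}

\begin{proof}[Proof of Theorem~\ref{thm-strict}]
\emph{Step 1: $\lambda>0$.} We measure the sets $\Gamma_t$ using the metric $D_{-h}$. Let $\Delta_\delta(z)$ be the $D_{-h}$-diameter of $B_\delta(z)$. On $F$, each $\Gamma_t$ with $t\in[\tau/2,\tau)$ has Euclidean diameter at least $\ep$. Its $D_{-h}$-diameter is therefore at least some random $m_0>0$ which does not depend on $t$. Since $\Gamma_t$ is connected,
\[
m_0\le\sum_{z\in\mathcal Z_\delta}\Delta_\delta(z)\mathbf 1\{\Gamma_t\cap B_\delta(z)\ne\emptyset\}.
\]
Integrating in $t$ and using \eqref{eqn-times}, we get on $F$ that
\begin{equation}\label{eqn-lw}
\frac{m_0\tau}2\le\sum_{z\in\mathcal Z_\delta}\mathsf O_\delta(z)\Delta_\delta(z)\mathbf 1_{N_\delta(z)} .
\end{equation}
Apply \eqref{eqn-cov} to $h$ and to $-h$. The factors $e^{\pm\xi h_\delta(z)}$ cancel, so $\mathsf O_\delta(z)\Delta_\delta(z)=\delta^{2\xi Q}YY'$, where $Y\eqD\mathsf O_1(0)$ and $Y'\eqD\Delta_1(0)$. By H\"older's inequality with exponents $4,2,4$ and Lemma~\ref{lem-nohole}, the right side of \eqref{eqn-lw} has mean at most $C\delta^{2\xi Q-2+a'}$ for some $a'>0$.

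The left side of \eqref{eqn-lw} is positive and does not depend on $\delta$. Hence $2\xi Q-2+a'\le0$. This says that $\lambda\ge a'/2>0$, which is equivalent to $d_\gamma>2+\gamma^2/2$.

\step{Step 2: strict monotonicity.} Let $\gamma_1<\gamma_2$, with corresponding parameters $\xi_i,Q_i,\lambda_i$, and put $s:=(\xi_2^2-\xi_1^2)^{1/2}>0$. Take independent normalized GFFs $g,g'$ and define $h$ by $\xi_2h=\xi_1g+sg'$. The objects $\Gamma_t,\tau,\mathsf O,N_\delta$ will refer to the $\gamma_2$-LQG metric of $h$.

Let $P$ be a geodesic from $0$ to $\partial B_{1/2}$ for the $\gamma_1$-LQG metric of $g$. Let $\mathcal Z_\delta(P)$ be the set of $z\in\mathcal Z_\delta$ for which $P$ meets $B_\delta(z)$. Fix $\zeta>0$. By \eqref{eqn-cov}, the moment bounds and a union bound, the following hold for all $z\in\mathcal Z_\delta$ with probability tending to $1$ as $\delta\to0$:
\begin{itemize}
\item $\mathsf O_\delta(z)\le\delta^{\xi_2Q_2-\zeta}e^{\xi_2h_\delta(z)}$;
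\item the distance across $\mathbb A_{\delta,2\delta}(z)$ in the $\gamma_1$-LQG metric of $g$ is at least $\delta^{\xi_1Q_1+\zeta}e^{\xi_1g_\delta(z)}$.
\end{itemize}
The path $P$ has finite length and crosses $\mathbb A_{\delta,2\delta}(z)$ for each $z\in\mathcal Z_\delta(P)$. These annuli have bounded overlap. So with probability tending to $1$,
\begin{equation}\label{eqn-Psum}
\sum_{z\in\mathcal Z_\delta(P)}e^{\xi_1g_\delta(z)}\le\delta^{-\xi_1Q_1-2\zeta}.
\end{equation}
Every $\Gamma_t$ meets $P$. By \eqref{eqn-times}, on $F$ and outside an event of probability tending to $0$,
\begin{equation}\label{eqn-tau}
\frac\tau2\le\delta^{\xi_2Q_2-\zeta}\sum_{z\in\mathcal Z_\delta(P)}e^{\xi_1g_\delta(z)}\,e^{sg'_\delta(z)}\mathbf 1_{N_\delta(z)} .
\end{equation}

We next average over $g'$. The variable $g'_\delta(z)$ has variance $\log\delta^{-1}$. Its covariance with $g'(w)$ is $-\log\max\{|w-z|,\delta\}$ for $w\in B_1$. By the Cameron--Martin theorem, tilting by $e^{sg'_\delta(z)}$ multiplies the length element by $|w-z|^{-s^2}$ on the annuli in the definition of $N_\delta(z)$. This factor is decreasing in $|w-z|$, so it can only decrease the ratios $\mathsf O_r(z)/\mathsf I_r(z)$. Therefore
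\[
\E\big[e^{sg'_\delta(z)}\mathbf 1_{N_\delta(z)}\mid g\big]\le\delta^{-s^2/2}\,\P[N_\delta(z)\mid g].
\]
By Lemma~\ref{lem-nohole} and a union bound, with probability tending to $1$ the right side is at most $\delta^{a-s^2/2}$ for all $z\in\mathcal Z_\delta$.

The path $P$ is determined by $g$. So \eqref{eqn-Psum} and the conditional Markov inequality show that, with probability tending to $1$, the right side of \eqref{eqn-tau} is at most
\[
\delta^{\xi_2Q_2-\xi_1Q_1-s^2/2+a-4\zeta}.
\]
Since $\tau>0$ and $\P[F]\ge1/2$, this exponent cannot be positive. Letting $\zeta\to0$ gives
\[
(\lambda_2+\xi_2^2/2)-(\lambda_1+\xi_1^2/2)\ge a>0 .
\]

\step{Step 3: the bounds \eqref{eqn-P}.} At $\gamma=\sqrt{8/3}$ we have $\lambda+\xi^2/2=1/4$. For general $\gamma$,
\[
d_\gamma^2\Big(\lambda+\frac{\xi^2}2-\frac14\Big)=\frac34d_\gamma^2-\Big(2+\frac{\gamma^2}2\Big)d_\gamma+\frac{\gamma^2}2 .
\]
The larger root of this quadratic in $d_\gamma$ is $\mathsf P(\gamma)$, and the smaller root is less than $1$. So Step 2 implies \eqref{eqn-P}.
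\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-all}]
We have $d_\gamma-2-\gamma^2/2=\lambda d_\gamma$. For small $\gamma$ the claim follows from Theorem~\ref{thm-main}. On compact subsets of $(0,2)$ it follows from Theorem~\ref{thm-strict} and continuity. For $\gamma\ge\sqrt{8/3}$, Theorem~\ref{thm-dg} gives $\xi\le1/2$, hence $1>\lambda\ge1/4-\xi^2/2\ge1/8$. Since $d_\gamma$ is bounded, this covers the remaining range.
\end{proof}

\end{document}
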